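\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cH{\mathcal{H}}
\newcommand\cX{\mathcal{X}}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\p}[1]{\bigskip \noindent \emph{#1}.}

\title[Homomorphisms from $\Aut(F_n)$ to mapping class groups]{Homomorphisms from finite-index subgroups of $\Aut(F_n)$ to mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

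\begin{document}

\begin{abstract}
We prove that every homomorphism from a finite-index subgroup of $\Aut(F_n)$, $n \geq 5$, to the mapping class group of a surface of genus at most $2^n/n^C$ has finite image, where $C$ is an absolute constant. In this range of genera, this answers the finite-index form of a question of Bridson and Vogtmann. For $n$ large we obtain the same conclusion when the target is the fundamental group of a closed negatively curved manifold of any dimension. The proofs combine two symmetry arguments with a version of Garland's method that tolerates errors.
\end{abstract}

\maketitle

\section{Introduction}

Let $F_n$ be the free group of rank $n$. For a connected, orientable surface $S$ of finite type, let $\Mod(S)$ be its mapping class group. Our main theorem is as follows.

\begin{theorem}\label{thm:main}
There is a constant $C$ with the following property. Let $n \geq 5$, let $\Gamma$ be a subgroup of finite index in $\Aut(F_n)$, and let $S$ be a surface of genus at most $2^n/n^C$. Then every homomorphism $\Gamma \to \Mod(S)$ has finite image.
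\end{theorem}

The index of $\Gamma$ is arbitrary, as are the numbers of punctures and boundary components of $S$. The corresponding statement for $\Out(F_n)$ follows at once.

Kaimanovich--Masur \cite{km} and Farb--Masur \cite{fm} proved that an irreducible lattice of higher rank, such as a finite-index subgroup of $\SL_n(\Z)$ with $n \geq 3$, has finite image in every mapping class group. In their 2006 problem list \cite{bv}, Bridson and Vogtmann ask for an analogue:
\begin{itemize}
\item For $n \geq 4$, does every homomorphism from $\Aut(F_n)$ to the mapping class group of a closed surface have finite image?
\end{itemize}
Subgroups of finite index enter this question as soon as one cuts along an invariant multicurve, since the group may permute the pieces. Conversely, a homomorphism defined on a subgroup of finite index induces one from all of $\Aut(F_n)$ to the mapping class group of a disconnected surface.

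Theorem~\ref{thm:main} settles the finite-index form of the question for each genus $g$ once $n$ exceeds $(1+o(1))\log_2 g$. We do not settle the question for fixed $n$ and arbitrarily large $g$. The next theorem is what we prove with no bound on the genus. It applies in particular to $\Gamma=\Aut(F_n)$.

\begin{theorem}\label{thm:allgenus}
There is a constant $C$ with the following property. Let $n \geq 4$, let $\Gamma$ be a subgroup of finite index in $\Aut(F_n)$, let $S$ be a closed surface of genus at least $2$, and let $\rho : \Gamma \to \Mod(S)$ be a homomorphism.
\begin{enumerate}
\item The kernel of $\rho$ contains a nontrivial power of every Nielsen transformation.
\item If the image of $\rho$ is infinite, it contains a direct product of $\lfloor 2^n/n^C \rfloor$ nonabelian free groups.
\end{enumerate}
\end{theorem}

\p{Prior results} Bridson and Vogtmann \cite{bv} observe that an infinite quotient of $\Aut(F_n)$ contains the symmetric group on $n+1$ letters, so that the Hurwitz bound forces the genus to be very large. Theorem~\ref{thm:main} is therefore new only for proper subgroups. These may be torsion free, and their argument then gives nothing.

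Brendle and Hamidi-Tehrani \cite{bht} showed that $\Aut(F_n)$ does not embed in a mapping class group for $n \geq 3$. Bridson \cite{bridson} showed for $n \geq 4$ that Nielsen transformations are elliptic in every semisimple action on a complete CAT(0) space. It follows that their images in a mapping class group are roots of multitwists. Part (1) of Theorem~\ref{thm:allgenus} is a small refinement of this.

Kaluba--Nowak--Ozawa \cite{kno} and Kaluba--Kielak--Nowak \cite{kkn} proved that $\Aut(F_n)$ has property (T) for $n \geq 5$. This gives Theorem~\ref{thm:main} in genus at most $2$. We know of no published finiteness theorem for arbitrary $\Gamma$ in any higher genus. Some condition on $n$ is needed, since Grunewald and Lubotzky \cite{gl} showed that a finite-index subgroup of $\Aut(F_3)$ maps onto $F_2$.

\p{Symmetry arguments} Kordek and Margalit \cite{kordekmargalit}, building on an argument of Aramayona--Souto \cite{as}, call a set of commuting elements totally symmetric if conjugation realizes all of its permutations. Their principle is that a homomorphism either preserves such a set or collapses it, and that the target has few places to put an uncollapsed copy. Homomorphisms defined on the full braid group are by now well understood \cite{dhms}. Subgroups of finite index are harder, because conjugacy classes break apart; see the discussion in \cite{kszz}.

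We restore the symmetry by considering all conjugates of a homomorphism together. A totally symmetric set of three transvections is forced to collapse, and the collapse produces about $2^n$ commuting subgroups of the image. On a surface of small genus nearly all of them must be finite. A second symmetry argument, applied to vectors in a unitary representation, shows that certain subgroups of $\Aut(F_n)$ are nearly orthogonal. This allows us to pass from ``nearly all small subgroups have finite image'' to the finiteness of the whole image.

\p{Negatively curved targets} For hyperbolic targets the same argument needs no bound on the size of the target. A \emph{Hadamard manifold} is a complete, simply connected Riemannian manifold of nonpositive curvature.

\begin{theorem}\label{thm:hyp}
There is an $n_0$ with the following property. Let $\Lambda$ be a virtually torsion-free, word-hyperbolic group that acts properly by isometries on a Hadamard manifold. If $n \geq n_0$, then every homomorphism from a finite-index subgroup of $\Aut(F_n)$ to $\Lambda$ has finite image.
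\end{theorem}

This applies to the fundamental group of every closed negatively curved manifold, and to every hyperbolic subgroup of every $\GL_d(\Z)$. Some of these groups have property (T) themselves, for instance the cocompact lattices in $\Sp(d,1)$ with $d \geq 2$.

\p{Outline of the paper} Section~\ref{sec:tss} contains the two symmetry arguments. In Section~\ref{sec:proof} we prove a fixed point criterion (Lemma~\ref{lem:garland}) and deduce Theorems~\ref{thm:main} and~\ref{thm:allgenus}. Theorem~\ref{thm:hyp} is proved in Section~\ref{sec:hyp}.

\section{Two symmetry arguments}\label{sec:tss}

This section has two goals. The first is Lemma~\ref{lem:many}, which supplies exponentially many commuting subgroups. The second is Lemma~\ref{lem:blocks}, which estimates the angles between standard subgroups of $\Aut(F_n)$.

\p{Notation} Let $x_1,\dots,x_n$ be a basis of $F_n$, let $F_m=\langle x_1,\dots,x_m\rangle$, and let $[m]=\{1,\dots,m\}$. For $I \subseteq [n]$, let $A_I$ be the automorphism group of $\langle x_i : i \in I\rangle$, extended by the identity on the other basis elements. We write $A_m$ for $A_{[m]}$, so that $A_n=\Aut(F_n)$.

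A \emph{Nielsen transformation} multiplies one $x_i$ on the left or right by $x_j^{\pm1}$, with $j \neq i$, and fixes the other basis elements. These generate a subgroup $\SAut(F_n)$ of index two. The group $A_I$ is generated by the permutations and inversions of its letters together with any one Nielsen transformation. Hence $\langle A_I,A_J\rangle = A_{I \cup J}$ when $|I \cap J| \geq 2$.

Suppose that $\Gam{}$ is a normal subgroup of finite index in $A_n$ and that $\rho:\Gamma \to \Lambda$ is a homomorphism. We choose coset representatives $h_1,\dots,h_s$ for $\Gamma$ and set
\[
\rho_j(\gamma)=\rho(h_j^{-1}\gamma h_j), \qquad N_\rho=\bigcap_{j} \ker \rho_j.
\]
Then $N_\rho$ is a normal subgroup of $A_n$ contained in $\ker \rho$, and $\Gamma/N_\rho$ embeds in $\Lambda^s$.

\p{Totally symmetric sets of transvections} For a word $w$ that does not involve $x_i$, let $\tau_i(w)$ be the automorphism that sends $x_i$ to $x_iw$ and fixes the other basis elements. The map $w \mapsto \tau_i(w)$ is a homomorphism. For $w \in F_{n-3}$ the elements
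\[
a_1=\tau_n(w), \qquad a_2=\tau_{n-1}(w), \qquad a_3=\tau_{n-2}(w)
\]
form a totally symmetric set. For $v \in \Z^3$ we write $a^v=a_1^{v_1}a_2^{v_2}a_3^{v_3}$. The following lemma says that this set must collapse. Arguments of the same kind were used by Gersten \cite{gersten} and Bridson \cite{bridson}.

\begin{lemma}\label{lem:collapse}
Let $q:A_n \to \R$ be invariant under conjugation, and suppose that $v \mapsto q(a^v)$ is a quadratic form on $\Z^3$. Then $q(a_i)=0$ for each $i$.
\end{lemma}

\begin{proof}
The element $a_1a_2$ fixes $x_{n-1}x_n^{-1}$, and $a_1a_2a_3$ fixes both $x_{n-1}x_n^{-1}$ and $x_{n-2}x_n^{-1}$. After a change of basis, each of them therefore becomes $a_1$. By total symmetry, all seven nonempty products of distinct $a_i$ are conjugate, and so $q$ has a common value $c$ on them. Since $q(a^v)$ is quadratic,
\[
c=q(a_1a_2a_3)=\sum_{i<j}q(a_ia_j)-\sum_i q(a_i)=3c-3c=0. \qedhere
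\]
\end{proof}

Let $S$ be closed of genus $g \geq 2$, and let $\Mod(S)[3]$ be the kernel of the action on $H_1(S;\Z/3)$. We use the following facts, due to Birman--Lubotzky--McCarthy, Ivanov, and McCarthy \cite{blm,ivanov,mccarthy}.
\begin{itemize}
\item The group $\Mod(S)[3]$ is torsion free. Any of its elements that has no pseudo-Anosov component is a multitwist.
\item An abelian subgroup of $\Mod(S)[3]$ preserves a multicurve, and each complementary component, in such a way that its restriction to each component is trivial or is generated by one pseudo-Anosov class.
\item Free abelian subgroups of $\Mod(S)$ have rank at most $3g-3$.
\item A subgroup of $\Mod(S)$ that is not virtually abelian contains $F_2$.
\end{itemize}

\begin{lemma}\label{lem:finite}
Let $n \geq 4$, let $\Gamma$ be normal of finite index in $A_n$, and let $\rho:\Gamma \to \Mod(S)$ be a homomorphism. Then $\tau_n(F_{n-3})$ has finite image in $A_n/N_\rho$.
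\end{lemma}

\begin{proof}
Choose $e \geq 1$ so that $\alpha^e \in \rho^{-1}(\Mod(S)[3])$ for all $\alpha \in A_n$. For $f \in \Mod(S)[3]$, let $Q_1(f)$ be the sum of $(\log \lambda)^2$ over the stretch factors $\lambda$ of the pseudo-Anosov components of $f$. Let $Q_2(f)$ be the sum of the squares of the exponents of $f$ if $f$ is a multitwist, and $0$ otherwise. Set
\[
q_i(\alpha)=\sum_{j=1}^s Q_i(\rho_j(\alpha^e)), \qquad i=1,2.
\]
Conjugating $\alpha$ permutes the elements $\rho_j(\alpha^e)$ up to conjugacy in $\Mod(S)$. Thus $q_1$ and $q_2$ are invariant under conjugation.

Fix $w \in F_{n-3}$. For each $j$ the elements $\rho_j(a^{ev})$ form an abelian subgroup of $\Mod(S)[3]$. On each of its pseudo-Anosov components, the logarithm of the stretch factor is the absolute value of a linear function of $v$. So $q_1(a^v)$ is a quadratic form, and Lemma~\ref{lem:collapse} shows that every $\rho_j(a_i^e)$ is a multitwist.

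For fixed $j$ these three multitwists commute, and hence are supported on a common multicurve. The exponents of $\rho_j(a^{ev})$ are then linear in $v$, so $q_2(a^v)$ is also a quadratic form. A second application of Lemma~\ref{lem:collapse} gives $\tau_n(w)^e \in N_\rho$.

The image of $\tau_n(F_{n-3})$ is therefore a torsion subgroup of $A_n/N_\rho$. The latter group is virtually torsion free, so this subgroup is finite.
\end{proof}

\p{From collapse to commuting subgroups} Partitioning the basis gives only $\lfloor n/k \rfloor$ commuting conjugates of $A_k$. Once the transvections have collapsed, we can find many more.

\begin{lemma}\label{lem:many}
Let $n > 2k$, and let $N$ be a normal subgroup of $A_n$ such that $\tau_n(F_k)$ has finite image in $A_n/N$. There are a finite-index subgroup $K$ of $A_k$ and elements $t_E \in A_n$, indexed by the subsets $E \subseteq [n-2k]$, such that $t_EKt_E^{-1}$ and $t_{E'}Kt_{E'}^{-1}$ commute modulo $N$ whenever $E \neq E'$.
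\end{lemma}

\begin{proof}
Write $y_j=x_{k+j}$ for $1 \leq j \leq n-k$, and let $A'=A_{[n]\setminus[k]}$. For $\alpha \in A_k$ and $w \in F_k$ we have $\alpha\tau_n(w)\alpha^{-1}=\tau_n(\alpha(w))$. So $A_k$ acts by conjugation on the finite image of $\tau_n(F_k)$. Let $K$ be the kernel of this action.

Let $Z$ be the group of elements of $A_n$ that commute with $K$ modulo $N$. It contains $N$, $A'$, and $\tau_n(F_k)$. Hence it contains every Nielsen transformation that multiplies some $y_j$ by some $x_i^{\pm1}$ with $i \leq k$.

For a tuple $u=(u_1,\dots,u_k)$ of words in the $y_j$, let $t(u)$ be the automorphism that sends $x_i$ to $x_iu_i$ for $i \leq k$ and fixes the $y_j$. We claim that
\[
t(u)Kt(u)^{-1} \subseteq Z
\]
if $u$ is part of a basis of $\langle y_1,\dots,y_{n-k}\rangle$. After conjugating by an element of $A'$, we may assume that $u_i=y_i$. Consider the three automorphisms given for all $i \leq k$ by
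\[
\beta: y_i \mapsto x_iy_i, \qquad \sigma: x_i \leftrightarrow y_i, \qquad \gamma: y_i \mapsto y_i^{-1}x_i.
\]
Then $t(u)=\beta\sigma\gamma$, and $\beta$ and $\gamma$ lie in $Z$. Modulo $N$, the group $t(u)Kt(u)^{-1}$ is thus equal to $\beta(\sigma K\sigma^{-1})\beta^{-1}$. This lies in $\beta A'\beta^{-1}\subseteq Z$, which proves the claim.

For $E \subseteq [n-2k]$ and $i \leq k$, let $w_{E,i}$ be the product of the $y_{j+i}$ with $j \in E$, in increasing order of $j$. Let $t_E=t(w_{E,1},\dots,w_{E,k})$. Then
\[
t_E^{-1}t_{E'}=t(u), \qquad \text{where } u_i=w_{E,i}^{-1}w_{E',i}.
\]
Suppose that $E \neq E'$, and let $j$ be the least element of their symmetric difference. After cancellation, $u_i$ contains $y_{j+i}^{\pm1}$ exactly once, and all of its other letters have larger index. Replacing $y_{j+k},\dots,y_{j+1}$ in turn by $u_k,\dots,u_1$ therefore yields a basis. The lemma now follows from the claim.
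\end{proof}

\p{Symmetric families of vectors} In a unitary representation, we write $P_H$ for the orthogonal projection onto the vectors fixed by a subgroup $H$. If $H$ and $H'$ generate $G$, we define
\[
\cos(H,H')=\sup \|P_HP_{H'}-P_G\|,
\]
where the supremum is over all unitary representations of $G$. By complexifying, the same bound applies to orthogonal representations. Angles of this sort were used by Dymara--Januszkiewicz \cite{dj} and Ershov--Jaikin-Zapirain \cite{ej}.

We need the following consequence of the Kazhdan constants computed in \cite{kkn}.

\begin{theorem}[Kaluba--Kielak--Nowak]\label{thm:kkn}
There is a $\kappa>0$ such that the following holds for all $m \geq 9$. If a unitary representation of $\SAut(F_m)$ has no nonzero invariant vector, then for each vector $v$ there is a Nielsen transformation $s$ with $\|sv-v\| \geq \kappa m^{-1/2}\|v\|$.
\end{theorem}

The next lemma is an analogue for vectors of the collapse principle. If two vectors in a symmetric family are correlated, then all of them are, and their average is large.

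\begin{lemma}\label{lem:angle}
There is a constant $C_0 \geq 1$ such that if $|I|=m \geq 9$ and $a,b \in I$ are distinct, then
\[
\cos(A_{I\setminus\{a\}},A_{I\setminus\{b\}}) \leq C_0/m.
\]
\end{lemma}

\begin{proof}
It suffices to consider a representation of $A_I$ with no nonzero invariant vector. Let $P$ be the projection for $A_{I\setminus\{a\}}$ and let $\sigma$ be the transposition $(a\ b)$. We must bound $\|P\sigma P\sigma\|=\|P\sigma P\|$. As $P\sigma P$ is self-adjoint, it is enough to bound $|c|$, where $c=\langle v,\sigma v\rangle$ for a unit vector $v$ with $Pv=v$.

For $i \in I$ let $v_i=\pi v$, where $\pi$ is any permutation of $I$ with $\pi(a)=i$. This does not depend on $\pi$. The vector $v_i$ is fixed by $A_{I\setminus\{i\}}$, and the symmetric group permutes the $v_i$. Hence $\langle v_i,v_j\rangle=c$ for all $i \neq j$, and the average $\bar v$ of the $v_i$ satisfies
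\[
\|\bar v\|^2=\frac1m+\frac{m-1}{m}\,c.
\]

The projection of $v_i$ to the $\SAut(F_m)$-invariant vectors is also fixed by an inversion, and so it is zero. Thus Theorem~\ref{thm:kkn} applies to $\bar v$. A Nielsen transformation fixes all but two of the $v_i$, and so moves $\bar v$ by at most $4/m$. We obtain $0 \leq \|\bar v\|^2 \leq 16/(\kappa^2m)$, which gives the required bound on $|c|$.
\end{proof}

We next pass from single letters to blocks of letters. The argument is modeled on estimates for random walks on high-dimensional expanders due to Dikstein--Dinur \cite{dd} and Alev--Parzanchevski \cite{ap}.

\begin{lemma}\label{lem:blocks}
Let $B$ and $B'$ be disjoint subsets of $I$, each with $b \geq 1$ elements, and suppose that $|I|-2b \geq 9$. Then
\[
\cos(A_{I\setminus B},A_{I\setminus B'}) \leq \frac{C_0\,b}{|I|-2b}.
\]
\end{lemma}

\begin{proof}
Let $\lambda=C_0/(|I|-2b)$. We may assume that $\lambda \leq 1$. For disjoint subsets $D$ and $D'$ of a set $J$ that together omit at least $|I|-2b$ elements of $J$, let
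\[
s(J;D,D')=1-\cos^2(A_{J\setminus D},A_{J\setminus D'}).
\]
This is symmetric in $D$ and $D'$. By the Pythagorean theorem, it is the largest $s \leq 1$ such that
\[
\|v-P_{A_{J\setminus D}}v\|^2 \geq s\,\|v-P_{A_J}v\|^2
\]
for every vector $v$ fixed by $A_{J\setminus D'}$, in every unitary representation of $A_J$.

Suppose that $D=D_0 \sqcup \{a\}$ with $D_0$ nonempty. Such a vector $v$ is also fixed by $A_{J\setminus(D_0\cup D')}$. Applying the displayed inequality first in $A_{J\setminus D_0}$ and then in $A_J$ gives
\[
s(J;D,D') \geq s(J\setminus D_0;\{a\},D')\; s(J;D_0,D').
\]
By Lemma~\ref{lem:angle} and induction on $|D|+|D'|$, we get $s(J;D,D') \geq (1-\lambda^2)^{|D||D'|}$. In particular $s(I;B,B') \geq 1-b^2\lambda^2$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:allgenus}}\label{sec:proof}

We need one more tool, a criterion for a group to have a fixed point in a Hadamard manifold. It is based on Garland's method \cite{garland}, in the nonlinear form due to Wang \cite{wang} and Izeki--Nayatani \cite{in}. That method asks for all vertex stabilizers of a complex to have fixed points. We will know this only for most of them, and so we begin by deleting the others.

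Throughout, $\varepsilon=10^{-4}$ and $\eta=10^{-2}$, and $(i,j,\ell)$ denotes any ordering of $\{1,2,3\}$. An \emph{$\varepsilon$-triangle} in a group $G$ consists of subgroups $H_i$ and $H_{ij}=H_{ji}$ with
\[
\langle H_i,H_j\rangle=G, \quad \langle H_{ij},H_{i\ell}\rangle=H_i, \quad \cos(H_i,H_j)\leq\varepsilon, \quad \cos(H_{ij},H_{i\ell})\leq\varepsilon.
\]

\p{Deleting a small set} Suppose that $G$ has an $\varepsilon$-triangle and acts transitively on a finite set $\Omega$. Let $\mu$ be the uniform probability measure on $\Omega$. We call the $H_i$-orbits \emph{$i$-vertices} and the $H_{ij}$-orbits \emph{$ij$-edges}. The \emph{density} of a set $Y$ in a set $O$ is $\mu(Y\cap O)/\mu(O)$. The proof of the next lemma is in the spirit of the ``fat faces'' argument of Kaufman--Kazhdan--Lubotzky \cite{kkl}.

\begin{lemma}\label{lem:delete}
For each $i$, let $U_i \subseteq \Omega$ be an $H_i$-invariant set with $\mu(U_i)\leq\varepsilon$. There are $H_i$-invariant sets $V_i \supseteq U_i$ and $H_{ij}$-invariant sets $W_{ij}=W_{ji} \subseteq \Omega\setminus(V_i\cup V_j)$ such that
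\begin{enumerate}
\item $\mu(W_{ij}) \geq 1/2$, and
\item $W=W_{12}\cap W_{13}\cap W_{23}$ has density at least $1-6\eta$ in each $ij$-edge contained in $W_{ij}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following mixing estimate. Suppose that $H$ and $H'$ generate $L$, with $\cos(H,H')\leq\varepsilon$. Let $O$ be an $L$-orbit, and let $Y \subseteq O$ be an $H'$-invariant set of density at most $\alpha$. Then
\begin{equation}\label{eq:mix}
\text{the $H$-orbits in which $Y$ has density $>2\alpha$ have total measure $\leq (\varepsilon/\alpha)^2\mu(Y)$.}
\end{equation}
Indeed, the function $P_H1_Y-P_L1_Y$ exceeds $\alpha$ on these orbits, and its squared norm in $L^2(\mu)$ is at most $\varepsilon^2\mu(Y)$.

Start with $V_i=U_i$ and $E_{ij}=E_{ji}=\emptyset$. Apply the following moves, one at a time, until neither is possible.
\begin{itemize}
\item[(V)] Add to $V_i$ a new $i$-vertex in which one of $V_j$, $V_\ell$, $E_{ij}$, $E_{i\ell}$ has density greater than $\eta$.
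\item[(E)] If no move (V) is possible, add to $E_{ij}$ an $ij$-edge outside $V_i\cup V_j\cup E_{ij}$ in which one of $V_\ell$, $E_{i\ell}$, $E_{j\ell}$ has density greater than $2\eta$.
\end{itemize}
The process ends because $\Omega$ is finite. Let $v=\sum_i\mu(V_i)$ and $e=\sum_{i<j}\mu(E_{ij})$.

We first claim that $e \leq 2\cdot10^{-4}v$ at all times. Let $Y$ be $V_\ell$ or $E_{i\ell}$, both of which are $H_{i\ell}$-invariant. Let $O$ be an $i$-vertex, and consider the $ij$-edges in $O$ that have so far been added on account of $Y$. When the last of them was added, $O$ was not in $V_i$ and no move (V) was possible. So at that moment $Y$ had density at most $\eta$ in $O$. Since $Y$ only grows, at that moment it also had density greater than $2\eta$ in each of these edges. By \eqref{eq:mix}, their total measure is at most $10^{-4}\mu(Y\cap O)$. The same reasoning applies to $E_{j\ell}$ and the $j$-vertices. Summing over vertices gives
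\[
\mu(E_{ij}) \leq 10^{-4}\bigl(\mu(V_\ell)+\mu(E_{i\ell})+\mu(E_{j\ell})\bigr).
\]
Thus $e \leq 10^{-4}(v+2e)$, and the claim follows.

We next claim that $v \leq 6\varepsilon$ at all times. Suppose that this holds just before a move (V). Each $i$-vertex added so far, including the new one, meets one of the current sets $V_j$, $V_\ell$, $E_{ij}$, $E_{i\ell}$ with density greater than $\eta$. By Markov's inequality, the vertices accounted for by the sets $E_{ij}$ contribute at most $2e/\eta \leq 0.04v$ in total. Since $\mu(V_j) \leq 6\varepsilon \leq \eta/2$, we may apply \eqref{eq:mix} with $O=\Omega$ and $\alpha=\eta/2$. It shows that the other added vertices contribute at most $8\cdot10^{-4}v$. So after the move $v$ is at most $3\varepsilon+0.05\cdot6\varepsilon$, which proves the claim.

At the end of the process, let $W_{ij}=\Omega\setminus(V_i\cup V_j\cup E_{ij})$. The two claims give (1). Within an $ij$-edge contained in $W_{ij}$, the complement of $W$ is covered by $V_\ell$, $E_{i\ell}$, and $E_{j\ell}$. Since no move (E) is possible, (2) holds.
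\end{proof}

\p{The fixed point criterion} A \emph{bundle} over $\Omega$ is a disjoint union $\cX=\bigsqcup_{z\in\Omega}X_z$ of Hadamard manifolds, with an action of $G$ in which each $g$ maps $X_z$ isometrically onto $X_{gz}$. For a subgroup $H$, we say that $z \in \Omega$ is \emph{$H$-elliptic} if its stabilizer in $H$ fixes a point of $X_z$. The set of $H$-elliptic points is $H$-invariant, and $\cX$ has an $H$-equivariant section over it.

\begin{lemma}\label{lem:garland}
Suppose that $G$ has an $\varepsilon$-triangle and acts transitively on a finite set $\Omega$, and let $\cX$ be a bundle over $\Omega$. Suppose for each $i$ that the points that are not $H_i$-elliptic have measure at most $\varepsilon$. Then every point of $\Omega$ is $G$-elliptic.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:delete}, taking $U_i$ to be the set of points that are not $H_i$-elliptic. The group $H_i$ acts by isometries on the Hadamard manifold $\prod_{z\notin V_i}X_z$. Its fixed set $\cF_i$ consists of the equivariant sections, and is a nonempty, complete, totally geodesic submanifold. On $\cF=\cF_1\times\cF_2\times\cF_3$ we consider the smooth function
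\[
\cE(f_1,f_2,f_3)=\sum_{i<j}\sum_{z\in W_{ij}}d_{ij}(z)^2, \qquad \text{where } d_{ij}(z)=d(f_i(z),f_j(z)).
\]

We claim that $\|\nabla\cE\|^2 \geq 4\cE$. Fix a point of $\cF$. The space
\[
\cH_i=\bigoplus_{z\notin V_i}T_{f_i(z)}X_z
\]
is an orthogonal representation of $H_i$, and its invariant vectors form the tangent space of $\cF_i$. Define $\xi_{ij}\in\cH_i$ by $\xi_{ij}(z)=\exp_{f_i(z)}^{-1}f_j(z)$ for $z \in W_{ij}$, and by $\xi_{ij}(z)=0$ otherwise. This vector is fixed by $H_{ij}$, and $\sum_{i\neq j}\|\xi_{ij}\|^2=2\cE$. The $i$th component of $\nabla\cE$ is $-2P_{H_i}(\xi_{ij}+\xi_{i\ell})$.

We estimate $T=2\sum_i\langle\xi_{ij},\xi_{i\ell}\rangle$ from both sides. For $z \in W$, nonpositive curvature gives $d_{j\ell}(z) \geq |\xi_{ij}(z)-\xi_{i\ell}(z)|$. Squaring and summing over $i$, we obtain
\[
2\sum_i\langle\xi_{ij}(z),\xi_{i\ell}(z)\rangle \geq d_{12}(z)^2+d_{13}(z)^2+d_{23}(z)^2.
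\]
The function $d_{ij}$ is constant on each $ij$-edge in $W_{ij}$. So by part (2) of Lemma~\ref{lem:delete}, the points of $W$ contribute at least $(1-6\eta)\cE$ to $T$. For the same reason, the remaining points contribute at least
\[
-\sum_{i\neq j}\sum_{z\in W_{ij}\setminus W}d_{ij}(z)^2 \geq -12\eta\,\cE.
\]
Thus $T \geq (1-18\eta)\cE$. On the other hand, since $\cos(H_{ij},H_{i\ell})\leq\varepsilon$,
\begin{align*}
2\langle\xi_{ij},\xi_{i\ell}\rangle
&\leq 2\langle P_{H_i}\xi_{ij},P_{H_i}\xi_{i\ell}\rangle+2\varepsilon\|\xi_{ij}\|\|\xi_{i\ell}\| \\
&\leq \tfrac12\|P_{H_i}(\xi_{ij}+\xi_{i\ell})\|^2+\varepsilon\bigl(\|\xi_{ij}\|^2+\|\xi_{i\ell}\|^2\bigr).
\end{align*}
Hence $T \leq \frac18\|\nabla\cE\|^2+2\varepsilon\cE$. As $1-18\eta-2\varepsilon \geq 1/2$, the claim follows.

The claim says that $\|\nabla\sqrt{\cE}\| \geq 1$ wherever $\cE>0$. Choose a base point $o \in \cF$. The proper function $\sqrt{\cE}+\frac12d(o,\cdot)$ attains its minimum, and at the minimum we must have $\cE=0$. In particular, there are sections $f_1\in\cF_1$ and $f_2\in\cF_2$ that agree on $W_{12}$.

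It remains to account for the deleted points. Regard $\cX$ as a discrete $G$-set. For $i=1,2$, let $u_i\in\ell^2(\cX)$ be the indicator function of the image of $f_i$. Then $u_i$ is fixed by $H_i$, we have $\|u_i\|^2\leq|\Omega|$, and
\[
\langle u_1,u_2\rangle \geq |W_{12}| \geq |\Omega|/2 > \varepsilon\|u_1\|\|u_2\|.
\]
Since $\cos(H_1,H_2)\leq\varepsilon$, there is a nonzero $G$-invariant vector in $\ell^2(\cX)$. So $G$ has a finite orbit in $\cX$. This orbit meets each $X_z$ in a nonempty finite set, whose circumcenter is fixed by the stabilizer of $z$.
\end{proof}

\p{Counting commuting subgroups} All three theorems follow from the next proposition.

\begin{proposition}\label{prop:main}
There is a constant $C$ such that the following holds with $r(n)=\lfloor 2^n/n^C\rfloor$. Let $n \geq 4$, let $\Gamma$ be normal of finite index in $A_n$, and let $\rho:\Gamma\to\Lambda$ be a homomorphism such that $\tau_n(F_{n-3})$ has finite image in $A_n/N_\rho$. Suppose that $\Lambda$ acts by isometries on a Hadamard manifold $X$, and that $\rho(\Gamma)$ has no fixed point. Then $\rho(\Gamma)$ has infinite subgroups $L_1,\dots,L_{r(n)}$ with property (T) such that $L_a$ and $L_b$ commute for $a \neq b$.
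\end{proposition}

\begin{proof}
Let $\theta=\varepsilon/(2C_0)$ and $k=\lceil 2/\theta\rceil$. We will choose $C>2k$, so that $r(n)=0$ for $n \leq 2k$. We may thus assume that $n>2k$.

Let $\Omega=A_n/\Gamma$ and let $\cX=A_n\times_\Gamma X$ be the induced bundle. The coset $g\Gamma$ is $H$-elliptic exactly when $\rho(g^{-1}(H\cap\Gamma)g)$ has a fixed point in $X$. The proportion of cosets that are not $A_I$-elliptic depends only on $m=|I|$, because the groups $A_I$ with $|I|=m$ are conjugate. We denote it by $p(m)$. This is a nondecreasing function of $m$, and $p(n)=1$ by hypothesis. The proof has two steps.

\bigskip

\noindent\emph{Step 1. There is an absolute constant $C_1$ with $p(k)\geq n^{-C_1}$.}

\bigskip

Let $k<m\leq n$ and let $b=\lfloor\theta m\rfloor$. Then $b\geq\theta m/2$ and $m-3b\geq m/2 \geq 9$. Choose disjoint subsets $B_1,B_2,B_3$ of $[m]$, each with $b$ elements. Since $C_0b/(m-3b)\leq\varepsilon$, Lemma~\ref{lem:blocks} shows that the groups
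\[
H_i=A_{[m]\setminus B_i}, \qquad H_{ij}=A_{[m]\setminus(B_i\cup B_j)}
\]
form an $\varepsilon$-triangle in $A_m$.

Let $O$ be an $A_m$-orbit in $\Omega$ whose points are not $A_m$-elliptic. By Lemma~\ref{lem:garland}, there is an $i$ such that more than $\varepsilon|O|$ points of $O$ are not $H_i$-elliptic. Summing over all such orbits gives
\[
\varepsilon\,p(m)\leq 3\,p(m-b).
\]
We have $m-b\leq(1-\theta/2)m$. Starting from $m=n$, we therefore reach a number that is at most $k$ after at most $1+(2/\theta)\log n$ applications of this inequality. Hence
\[
p(k)\geq(\varepsilon/3)^{1+(2/\theta)\log n},
\]
which completes the first step.

\bigskip

\noindent\emph{Step 2. The image of $\rho$ has at least $2^{n-2k}p(k)$ commuting infinite subgroups with property (T).}

\bigskip

Apply Lemma~\ref{lem:many} with $N=N_\rho$, and replace $K$ by $K\cap\Gamma$. Since $K$ has finite index in $A_k$, it has property (T). For $g\in A_n$ and $E\subseteq[n-2k]$, let
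\[
L(g,E)=\rho(g^{-1}t_EKt_E^{-1}g).
\]
For fixed $g$ these groups commute pairwise, because $N_\rho$ is normal in $A_n$ and lies in $\ker\rho$.

If $L(g,E)$ is finite, then so is $\rho(g^{-1}t_E(A_k\cap\Gamma)t_E^{-1}g)$, and then the coset $t_E^{-1}g\Gamma$ is $A_k$-elliptic. So for each $E$, the group $L(h_j,E)$ is infinite for at least a proportion $p(k)$ of the coset representatives $h_j$. By averaging, there is a $j$ such that $L(h_j,E)$ is infinite for at least $2^{n-2k}p(k)$ sets $E$. This completes the second step.

\bigskip

The proposition follows, with $C=C_1+2k+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:allgenus}]
Neither statement is affected by passing to a subgroup of finite index, so we may assume that $\Gamma$ is normal in $A_n$. Every Nielsen transformation is conjugate to $\tau_n(x_1)$, and so (1) follows from Lemma~\ref{lem:finite}.

For (2), take $C$ from Proposition~\ref{prop:main}. We may assume that $r(n)\geq1$, so that $n$ is large and $\Gamma$ has property (T). Let $g$ be the genus of $S$. The group $\Mod(S)$ acts through $\Sp_{2g}(\Z)$ on the Siegel upper half-space $X$, which is a Hadamard manifold.

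Suppose that $\rho(\Gamma)$ has a fixed point in $X$. Then its image in $\Sp_{2g}(\Z)$ is finite, and a finite-index subgroup $\Gamma_0$ of $\Gamma$ maps into the Torelli group. The Torelli group is residually torsion-free nilpotent \cite{bl,hain}. Since $\Gamma_0$ has property (T), its image is trivial, and so $\rho(\Gamma)$ is finite.

Thus if $\rho(\Gamma)$ is infinite, it has no fixed point. Lemma~\ref{lem:finite} and Proposition~\ref{prop:main} then give commuting infinite subgroups $L_1,\dots,L_{r(n)}$ with property (T). None of them is virtually abelian, so each contains a copy of $F_2$. These copies commute and have trivial center, so they generate their direct product.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $C$ be the constant from Theorem~\ref{thm:allgenus}. We prove the theorem with the constant $C+2$. Let $g\leq 2^n/n^{C+2}$ be the genus of $S$.

First suppose that $S$ is closed and $g\geq2$. Then
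\[
3g-3<4g-1\leq 2^n/n^C-1<r(n).
\]
So $\Mod(S)$ does not contain $\Z^{r(n)}$, and the image is finite by Theorem~\ref{thm:allgenus}.

In general, pass to the pure mapping class group, cap the boundary components, and forget the punctures one at a time. By the capping and Birman exact sequences \cite{primer}, each kernel is abelian, free, or a closed surface group. The last quotient is the mapping class group of the closed surface if $g\geq2$, and it is virtually free if $g\leq1$. Every finite-index subgroup of $\Gamma$ has property (T), since $n \geq 5$, and so has finite image in any abelian, virtually free, or surface group. Together with the closed case, this shows that the image of $\Gamma$ is finite in the last quotient, and then in each earlier group in turn.
\end{proof}

\section{Homomorphisms to hyperbolic groups}\label{sec:hyp}

We end by applying Proposition~\ref{prop:main} to hyperbolic groups. We use the following standard facts about a word-hyperbolic group $\Lambda$; see \cite[Chapter III.$\Gamma$]{bh}. The centralizer of an element of infinite order is virtually cyclic. The stable word length
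\[
\|f\|=\lim_{m\to\infty}|f^m|/m
\]
is invariant under conjugation, satisfies $\|f^m\|=|m|\,\|f\|$, and vanishes only on elements of finite order.

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Choose $n_0\geq4$ so that $r(n)\geq2$ for all $n\geq n_0$. Let $\rho:\Gamma\to\Lambda$ be a homomorphism. We may assume that $\Gamma$ is normal in $A_n$, of index $s$.

We claim that $\tau_n(F_{n-3})$ has finite image in $A_n/N_\rho$. The function
\[
q(\alpha)=\sum_{j=1}^s\|\rho_j(\alpha^s)\|^2
\]
on $A_n$ is invariant under conjugation. A finitely generated abelian subgroup of $\Lambda$ is virtually cyclic, so on it the stable word length is the absolute value of a homomorphism to $\R$. Hence $q(a^v)$ is a quadratic form, and Lemma~\ref{lem:collapse} gives $q(\tau_n(w))=0$ for all $w\in F_{n-3}$. The image of $\tau_n(F_{n-3})$ is thus a torsion subgroup of the virtually torsion-free group $A_n/N_\rho$. This proves the claim.

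Suppose that $\rho(\Gamma)$ is infinite. Since the action on the Hadamard manifold is proper, $\rho(\Gamma)$ has no fixed point. By Proposition~\ref{prop:main}, the group $\Lambda$ has two commuting infinite subgroups $L_1$ and $L_2$ with property (T). As $\Lambda$ is virtually torsion free, $L_1$ has an element of infinite order. Its centralizer contains $L_2$, so $L_2$ is virtually cyclic. An infinite virtually cyclic group does not have property (T), and this contradiction proves the theorem.
\end{proof}

\end{document}
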